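# A scaling limit for hyperbolic spheres with many almost flat cone points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tree bijections have identified the Brownian sphere as the scaling limit of random hyperbolic spheres with many cusps. We use them to find a scaling limit of a different kind. We consider Weil–Petersson random spheres with two cusps and a random number, of order $a^{-2}$, of cone points of angle $2\pi-2a$. As $a\to0$ these surfaces, rescaled by $\sqrt a$, converge to a new random compact metric measure space. It has Hausdorff dimension two and is infinitesimally Euclidean almost everywhere. The law of its area is given by a string equation on an elliptic curve. This is the regime in which the curvature should become white noise, as in two-dimensional $R^2$ gravity.

## 1 Introduction

The tree bijections of Budd and Curien [5], Budd, Meeusen and Zonneveld [6] and Zonneveld [22] were designed to give access to distances in Weil–Petersson random surfaces. It is shown in [5] that a random sphere with $n$ cusps, rescaled by $n^{-1/4}$, converges to the Brownian sphere [15, 17]. More recently the Brownian plane was obtained as a scaling limit in [21]. The outlook of [22] raises the case of cone points and asks which other scaling limits can be reached.

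Unlike a cusp, a cone point can be a very small perturbation. A cone point of angle $2\pi-2a$ carries curvature $2a$, which is cancelled on average by the hyperbolic background. A region with $N$ such points should therefore have total curvature of order $a\sqrt N$. With about $a^{-2}$ points in total, this is of order one for macroscopic regions and small for small regions. One expects a random surface with white noise curvature, which looks flat from close by.

This is the picture of two-dimensional $R^2$ gravity, which should interpolate between smooth surfaces and the Brownian sphere. Its partition function was computed in the physics literature [12, 13]. To our knowledge, no limiting metric space has been obtained in this regime from any model. In this paper we prove that the limit exists for hyperbolic cone surfaces.

### 1.1 Almost flat cone points

Let $\mathcal M_n(a)$ be the moduli space of hyperbolic spheres with two labeled cusps and $n\ge1$ labeled cone points of angle $2\pi-2a$. Write $\mathrm{Vol}_n(a)$ for its Weil–Petersson volume. As in [7, 22], we sum over the number of points with a Boltzmann weight. Fix $m>0$ and choose $n$ with probability proportional to

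$$n^2\,\frac{z^n}{n!}\,\mathrm{Vol}_n(a),\qquad z=\frac{e^{-1-2ma^2}}{4a^2}.\tag{1}$$

We will see that these weights are summable for small $a$. The factor $n^2$ amounts to marking two cone points, and it removes the dominance of microscopic surfaces.

Given $n$, let $X\in\mathcal M_n(a)$ be Weil–Petersson random, with distance $d$. Let $X^\circ$ be the compact set left after removing the open horoball of area $a^3$ around each cusp.

**Theorem 1.** *For every $m>0$ there is a random compact metric measure space $(\mathbf X,\mathbf d,\boldsymbol\mu)$ such that*
$$\big(X^\circ,\ \sqrt a\,d,\ a\cdot\mathrm{area}\big)\xrightarrow[a\to0]{}(\mathbf X,\mathbf d,\boldsymbol\mu)$$
*in distribution for the Gromov–Hausdorff–Prokhorov topology.*

No subsequence is needed. The area of $X$ is $2an$, so the theorem includes the convergence of $A=2a^2n$. One may therefore also condition $A$ to lie in an interval that has positive limiting probability and whose endpoints are not atoms.

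In contrast with the Brownian sphere, which has dimension four, the limit is two-dimensional.

**Theorem 2.** *Almost surely $\mathbf X$ has Hausdorff dimension $2$. For $\boldsymbol\mu$-almost every point and every $\delta>0$, some neighborhood of the point has a $(1+\delta)$-bi-Lipschitz map onto an open subset of the plane that sends $\boldsymbol\mu$ to Lebesgue measure.*

The string equation of [6, 22] also has a limit.

**Theorem 3.** *The area $\boldsymbol\mu(\mathbf X)$ is almost surely positive, and for $\gamma\ge0$*
$$\mathbb E\,e^{-\gamma\boldsymbol\mu(\mathbf X)}=\frac{\nu''(m+\gamma)}{\nu''(m)}.$$
*Here $\nu=\nu(m)$, specified in Lemma 5, is a real solution of*
$$\int_{\mathcal H}e^{\pi u}\sqrt{u^3/3-4mu+\nu}\;du=0,\tag{2}$$
*where the Hankel contour $\mathcal H$ surrounds the negative axis and the three zeros.*

### 1.2 Earlier work

The spine construction goes back to Bowditch and Epstein [4], and our starting point is its form in [5, 6]. An extension to cone points in the presence of a cusp is announced in [22] as work of Budd and Zonneveld. We prove the case that we need (Proposition 4) and do not claim it as new. Volumes and string equations for cone angles larger than $\pi$ are studied in [1, 10, 20]. Ang [2] obtains a conformal scaling limit for random flat disks, which have no curvature in the bulk.

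Our trees are a continuous version of the fully parked trees studied in [9]. The level sets of the Busemann function behave like solutions of a forced Burgers equation. Lemma 10 was suggested by the Lévy and Markov solutions of Burgers' equation in [8, 16].

The proofs of uniqueness for the Brownian sphere rely on the confluence of geodesics: every geodesic can be approximated by pieces of geodesics towards the origin. Nothing of the sort is available in a space that is locally almost Euclidean. Instead we reconstruct the metric from the Busemann function and the lengths of its level sets.

### 1.3 Outline

Section 2 collects background, and Section 3 encodes a cone surface by a tree. In Section 4 we show that the branches of this tree converge to Lévy processes. Section 5 proves a uniform bound on the curvature of thin regions. In Section 6 we combine these to obtain the metric. We end with an outlook in Section 7.

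## 2 Background

The Weil–Petersson form on $\mathcal M_n(a)$ is defined in [19]. For cone angles below $2\pi$ it is a constant multiple of Goldman's form [11] on the holonomy representations [18]. We normalize it so that it equals $\sum d\ell\wedge d\tau$ for surfaces with geodesic boundaries.

We use the following case of [6, Theorem 1]. Consider spheres with one cusp and $n+1$ geodesic boundaries, whose spine is a given binary tree with the boundaries at its leaves. Let $2\varphi_{v,1},2\varphi_{v,2},2\varphi_{v,3}$ be the angles between the three shortest geodesics from an inner vertex $v$ to the cusp. Then the Weil–Petersson measure is $2^{n-1}\prod_v d\varphi_{v,1}d\varphi_{v,2}$, on a nonempty open set of angles.

We also need standard facts on Lévy processes without negative jumps [3, 14]. Let $\psi$ be such a process, not monotone, killed at an independent exponential time $\zeta$ of rate $q>0$. Write
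$$\mathbb E[e^{-u(\psi_t-\psi_0)};\,t<\zeta]=e^{t\kappa(u)}.$$
The exponent $\kappa$ is convex and has one positive zero $\Phi$. The scale function $V$ vanishes on $(-\infty,0)$, is continuous, positive and increasing on $(0,\infty)$, and has Laplace transform $1/\kappa$. From $y>0$ the process reaches $0$ before $\zeta$ with probability $e^{-\Phi y}$. Until it reaches $0$, its Green function is
$$G(y,y')=e^{-\Phi y}V(y')-V(y'-y).\tag{3}$$

If $\kappa(u)/u\to\infty$, the paths have unbounded variation. In that case $V(0)=0$, the marginals have no atoms, and $0$ is regular for both half-lines. In particular the infimum is attained once, at a continuity point. Finally, pointwise convergence of exponents implies convergence of the processes in the Skorokhod topology.

Constants $c,C$ may depend on $m$ but not on $a$. "With high probability" means with probability tending to one as $a\to0$.

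## 3 The spine of a cone surface

We call the two cusps the *origin* and the *tip*. Let $b$ be the Busemann function of the origin, increasing away from it. A *rib* is a geodesic ray into the origin along which $b$ decreases at unit rate. The *spine* is the closure of the set of points with more than one rib.

A shortest path never passes through a cone point of angle less than $2\pi$, so the argument of [6, Lemma 8] applies. The spine consists of finitely many geodesic arcs and contains all cone points. It becomes a tree when the tip is added, and we root it there. We call $X$ *generic* if the cone points and the tip are leaves and all other vertices have degree three. The *subtree* of a point is the part of the spine that it separates from the root.

Cutting along the spine turns $X$ into the region of the upper half-plane above a periodic chain of circular arcs, with $b=-\log\operatorname{Im}$. We orient each edge towards the root and parametrize it by the area $t$ swept by its ribs on one side. Let $\psi\in(0,\pi)$ be the angle between the edge and the gradient of $b$, which is the same on both sides. On a circular arc, $t$ and $\psi$ both equal the polar angle up to a sign and a constant. This gives

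$$d\psi=-dt,\qquad db=\cot\psi\,dt,\qquad d(\text{arc length})=\frac{dt}{\sin\psi}.\tag{4}$$

We have $\psi=a$ at a cone point and $\psi=0$ at the tip. At an inner vertex the outgoing value of $\psi$ is the sum of the two incoming ones. Hence

$$\psi(y)=a\cdot\#\{\text{leaves in the subtree of }y\}-(t\text{-length of that subtree}).\tag{5}$$

We call $\psi$ the *mass*. A rooted plane binary tree with edge lengths $t_e$ is *admissible* if its mass (5) vanishes at the root and lies in $(0,\pi)$ everywhere else.

**Proposition 4.** *Generic surfaces have full measure in $\mathcal M_n(a)$, and they are in bijection with admissible trees with $n$ labeled leaves. The Weil–Petersson measure becomes $2^{n-1}\prod_e dt_e$, where the product omits the root edge.*

*Proof.* An admissible tree determines $b$ through (4), and so it determines a chain of arcs. Glue the two copies of each edge. The total angle is $2\pi$ at inner vertices and $2\pi-2a$ at leaves. The two copies of the root edge are tangent arcs of equal radius, so they close up to a cusp. On the glued surface $b$ is $1$-Lipschitz and decreases at unit rate along vertical lines. These lines are therefore the ribs, and the tree is the spine.

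Generic surfaces thus form families of dimension $2n-2$. A non-generic spine has fewer edges. If $d>1$ edges enter the tip, there are $d-1$ additional ratios of radii, but at least $2d-2$ fewer free lengths. So the non-generic surfaces form a null set.

For the measure, fix the combinatorial tree, and develop a neighborhood of its inner part in the hyperbolic plane. In each of the $n+1$ sectors between consecutive leaves, $b$ is the Busemann function of a horocycle. Represent this horocycle by a vector $v_i\in\mathbb R^2$ in the usual way. At an inner vertex, the three determinants $|\det(v_i,v_j)|$ are proportional to the sines of the angles $\varphi$. Up to $SL_2$ and a common factor, the $v_i$ are therefore rational functions of these sines.

The holonomy $g_i$ around the $i$th leaf maps $v_i$ to $v_{i+1}$. It is then determined by its trace, since $g_iv_{i+1}=(\operatorname{tr}g_i)v_{i+1}-v_i$. Goldman's form is algebraic, so the density of its volume form with respect to $\prod d\varphi$ is a rational function of the traces and of the sines and cosines of the angles.

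The same description, with the same rational function, holds when the leaves are geodesic boundaries. There the function equals $\pm2^{n-1}$ on an open set of traces and angles, by Section 2. It is therefore constant.

Finally, the angles at a vertex with incoming masses $\psi_1,\psi_2$ are $(\psi_1,\psi_2,\pi-\psi_1-\psi_2)$. By (5), the map from the lengths $t_e$ to the incoming masses is triangular with diagonal entries $-1$. ∎

The *contour* goes once around the spine, from the root to the root, and has $t$-length $2an$. A point of $X$ is specified by the contour point $t$ on whose rib it lies and by a value $b\le b(t)$. In these coordinates the area element is $e^{b-b(t)}\,dt\,db$.

We use the rescaled quantities
$$h=\sqrt a\,b\ \ (\text{height}),\qquad \tau=\sqrt a\,t\ \ (\text{time along an edge}),\qquad s=at\in[0,A]\ \ (\text{contour time}).$$
Rescaled lengths and areas carry factors $\sqrt a$ and $a$.

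## 4 The limit of the spine

### 4.1 The generating function

Give a tree the weight $x$ per leaf and $e^{-\lambda t}$ for its total $t$-length, where
$$x=\frac1{2a^2},\qquad\lambda=\frac1a+2ma.$$
An admissible tree has total length $an$ and so has weight $(2z)^n$. By Proposition 4, the law (1) is this weight biased by $A^2$. The weight depends on $m$ only through a factor $e^{-mA}$.

Let $W(\psi)$ be the total weight of unlabeled trees with mass $\psi$ at the root and all other masses in $(0,\pi)$. As before we integrate over the lengths of the non-root edges. Removing the root edge gives

$$-W'+\lambda W=x\delta_a+W*W\quad\text{on }(0,\pi),\qquad W(\pi)=0.\tag{6}$$

Put
$$\kappa(u)=u-\lambda+2\int_0^\pi e^{-u\psi}W(\psi)\,d\psi,\qquad q=-\kappa(0).$$

**Lemma 5.** *For small $a$ we have $W\le Ca^{-2}$, and $\kappa$ is the exponent of a killed Lévy process. Moreover:*

1. *$\kappa(u)<0$ and $\kappa(u)^2\ge2ma(\sqrt m-u)$ for $|u|\le\sqrt m$.*
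2. *$q\asymp\sqrt a$, $\Phi\asymp1$, and $\sqrt a\,V(r)\le C(\sqrt a+\sqrt r)$ for $r\le\pi$. For $m\ge1$ we have $\limsup_{a\to0}\sqrt a\,\Phi/q\le C_0m^{-1/4}$, with an absolute constant $C_0$.*
3. *$\kappa/\sqrt a$ converges pointwise to an exponent $\kappa_\infty$ with*
$$\kappa_\infty(u)^2=\frac{u^3}3-4mu+\nu(m)+4E_\infty(u),$$
*where $E_\infty$ is the Laplace transform of a finite measure on $[\pi,2\pi]$. The number $\nu(m)$ solves (2).*

*Proof.* *Finiteness.* First keep only trees with at most $N$ leaves, and replace $x$ by $\vartheta x$ with $\vartheta\in[0,1]$. Then (6) holds with $\le$. Integrating it against $\psi e^{-u\psi}$ gives, for $|u|\le\sqrt m$,

$$\kappa(u)\kappa'(u)\le2xae^{-au}+u-\lambda\le au^2-2ma\le-ma.\tag{7}$$

For $\vartheta=0$ we have $\kappa<0<\kappa'$. By (7), neither factor can change sign as $\vartheta$ grows to $1$. Letting $N\to\infty$, we find $\int W\le\lambda/2$, and (7) holds for the true $\kappa$. This proves the first claim. Equation (6) then gives $W\le x+(\int W)^2\le Ca^{-2}$.

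*Bounds.* The Laplace transform of (6) reads
$$\kappa^2=P+4E,$$
where
$$P(u)=(u-\lambda)^2+4W(0)-4xe^{-au},\qquad E(u)=\int_\pi^{2\pi}e^{-u\psi}\,W*W(\psi)\,d\psi.$$

Evaluate this at $u=-i$. Since $\sin\le0$ on $[\pi,2\pi]$,
$$\operatorname{Im}\kappa(-i)^2\le\operatorname{Im}P(-i)\le4ma+a/3.$$
The bounds $\cos\psi\le1$ and $\sin\psi\le\psi$ give $\operatorname{Re}\kappa(-i)\le\kappa(0)<0$ and $\operatorname{Im}\kappa(-i)\le-\kappa'(0)<0$. Thus $-(\kappa^2)'(0)\le4ma+a/3$. As $P'(0)=-4ma$, we conclude that
$$4\pi E(0)\le-4E'(0)\le a/3.$$

Next, $P'(u)\ge c\min(au^2,u)-4ma$ for $u\ge0$. Also $P(\Phi)\le0$ and $P(0)\ge-4E(0)$. These facts give
$$-Ca\le P(0)\le C_0am^{3/2},\qquad\Phi\le C,\qquad\kappa(u)\ge c\min(\sqrt a\,u^{3/2},u)\ \text{ for }u\ge C.$$
So $q^2\le C_0a(1+m^{3/2})$. Convexity and (7) give $\Phi/q\le1/\kappa'(0)\le q/(ma)$. The bound on $V$ follows from $V(r)\le ue^{ur}/\kappa(u)$ with $u=C/r$.

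*Convergence.* We have $P(u)-P(0)=a(u^3/3-4mu)+O(a^2)$ on compact sets. So along subsequences, $\kappa/\sqrt a$ converges to an exponent of the stated form, with jumps at most $\pi$.

Let $\kappa_1,\kappa_2$ be two such limits, and let $\tilde V$ be the scale function of $\kappa_1+\kappa_2$. Then $\kappa_1-\kappa_2=(\kappa_1^2-\kappa_2^2)/(\kappa_1+\kappa_2)$ is the Laplace transform of the continuous function
$$g=(\nu_1-\nu_2)\tilde V+4(E_1-E_2)*\tilde V,$$
where we identify $E_j$ with its measure. Since $(\kappa_1-\kappa_2)''$ is the transform of a measure on $[0,\pi]$, the function $g$ vanishes on $[\pi,\infty)$. But $g=(\nu_1-\nu_2)\tilde V$ on $[0,\pi]$, and $\tilde V(\pi)>0$. Hence $\nu_1=\nu_2$ and $g=0$, so the limit is unique.

Finally let $p=u^3/3-4mu+\nu$. In a right half-plane, $\kappa_\infty-\sqrt p=O(e^{-\pi\operatorname{Re}u}|u|^{-3/2})$. This difference is therefore the transform of a continuous function that vanishes on $[0,\pi]$. Adding this function to
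$$w(\psi)=\frac1{2\pi i}\int_{\mathcal H}e^{\psi u}\sqrt p\,du$$
gives the density of the jump measure, which vanishes beyond $\pi$. So $w(\pi)=0$, which is (2). ∎

### 4.2 The skeleton

Follow a path in the tree towards the root. Subtrees branch off on either side with weight $W(y)\,dy\,dt$, and the path itself has weight $e^{-\lambda t}$. Before we impose $0<\psi<\pi$, the mass along the path is therefore the Lévy process with drift $-1$, jump measure $2W$ and killing rate $q$. Its exponent is $\kappa$. Each jump carries a uniformly chosen side and an independent subtree.

Let $s_1,s_2,\dots$ be independent uniform contour times. The *$k$-skeleton* is the union of the paths from the first $k$ of the corresponding points to the root. We view it as a plane binary tree with $k$ labeled leaves.

**Proposition 6.** *For each $k\ge2$, the area $A$, the shape of the $k$-skeleton, and the masses along its edges as functions of $\tau$ converge jointly in distribution. In the limit $A>0$ and all edges have positive duration. The mass stays away from $\pi$, approaches $0$ only at the leaves and the root, and spends no time at $\pi/2$.*

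*Proof.* Let $\mathbf N$ be $a^{-1}$ times the weight measure on admissible trees, and put $\mathbf N_k=\mathbf N\otimes ds_1\cdots ds_k$. Under $\mathbf N_k$ the skeleton is obtained by summing over shapes and building the edges from the leaves to the root. Each non-leaf edge starts at the sum of the final masses of its two children.

- An inner edge is the Lévy process stopped at a time with measure $d\tau=\sqrt a\,dt$.
- The root edge is the Lévy process run until it reaches $0$.
- A leaf edge has measure $\sqrt a\,\mathcal L$, where
$$\mathcal L=\delta_\emptyset+\int2W(y)\,dy\int_0^\infty dt\ \mathbb P_y\big((\psi_{t'})_{t'\le t}\in\cdot\,;\ \psi>0\text{ and alive until }t\big).$$

Throughout we require survival and $0<\psi<\pi$. In $\mathcal L$, the variable $y$ is the mass at the marked point, and the factor $2$ counts its sides. We regard the subtree of the marked point as an initial jump from $0$. The empty path $\delta_\emptyset$ covers the case in which the marked point lies on the path of another one. The $2k-2$ factors $\sqrt a$ account for the overall factor $a^k/a$.

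Decompose the unconstrained process at its overall infimum. It descends a distance $l$ with probability $e^{-\Phi l}$, and is then killed, at rate $q$, before it descends further. This shows that

$$\mathcal L=\frac\Phi q\cdot(\text{law of the path after the infimum, measured from the infimum}).\tag{8}$$

By Lemma 5, all three kinds of edge measure converge as finite measures. The facts in Section 2 show that the post-infimum path, the hitting time of $0$ and the constraints are almost surely continuous functionals of the limit. They also give the stated path properties.

So the skeleton converges under $\mathbf N_k$. The limit is nonzero, because small leaf edges can be followed by a root edge that reaches $0$ before $\pi$. The convergence holds for every $m>0$, so the continuity theorem for Laplace transforms gives joint convergence with $A$.

By Lemma 5, the limiting mass of $\mathbf N_2$ is $O(m^{-1/2})$ as $m\to\infty$. Hence there is no atom at $A=0$. Our probability law with $k$ samples is proportional to $A^{2-k}\mathbf N_k$, and the claim follows. ∎

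*Proof of Theorem 3.* Let $\nu_a=P(0)/a$. Differentiating twice in $m$ gives $\nu_a''=8a+4\mathbf N[A^2]$. The right side is monotone in $m$, and it converges to a continuous function by Proposition 6. Since $\nu_a\to\nu$, this function is $\nu''$. Replacing $m$ by $m+\gamma$ multiplies $\mathbf N$ by $e^{-\gamma A}$. This gives the formula for the limit of $A$, which is $\boldsymbol\mu(\mathbf X)$ by Theorem 1. ∎

On the event $\{A\le A_0\}$ our law is at most $CA_0^2\,\mathbf N$. We use this to exclude two microscopic accidents.

**Lemma 7.** *With high probability the root edge has $t$-length at least $100a^3$, and no part of the contour of $t$-length $100a^3$ contains two leaves.*

*Proof.* Put $\epsilon=100a^3$. Trees with a shorter root edge have weight at most $\int_0^\epsilon W*W\le Ca^{-4}\epsilon^2$. Two leaves that are this close are joined to their branch point by paths of length at most $\epsilon$. Such trees have weight at most $x^2\epsilon^2$. Both events have $\mathbf N$-measure $O(a)$. ∎

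So with high probability the horoball removed at the tip is embedded and free of cone points. By the symmetry between the cusps, the same holds at the origin. The horoball there is then a set $\{h<h_0\}$ that avoids the spine.

Let $o$ be the point where the root edge enters the horoball at the tip. Its mass is of order $a^3$. From now on the skeleton ends at $o$, and we normalize $h(o)=0$.

**Lemma 8.** *For $r\le\pi$ let $Y_r=\int\mathbf 1_{\psi\le r}\,d\tau/\psi$ along a leaf edge. Then for integers $p\ge1$,*
$$\sqrt a\,\mathcal L(Y_r^p)\le C\,p!\,\big(C(\sqrt a+\sqrt r)\big)^p.$$
*Moreover, the convergence in Proposition 6 holds jointly with uniform convergence of the heights and rescaled arc lengths along the skeleton.*

*Proof.* Put $f(y)=\sqrt a\,\mathbf 1_{y\le r}/y$ and $\chi(y)=1-e^{-\Phi y}$, so that $G1=\chi/q$. By (3),
$$G(f\chi)(y)\le\sqrt a\,\Phi\int_0^rG(y,y')\,dy'\le\sqrt a\,\Phi\,(y\wedge r)V(r)\le C(\sqrt a+\sqrt r)\chi(y).$$
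Iterating this in $\mathcal L(Y_r^p)=p!\int2W\,(Gf)^pG1$ gives the bound.

On the root edge we use $G(y,y')\le V(y')$. The expectation of the same integral, stopped at $o$, is then at most $C(\sqrt r+\sqrt a\log(1/a))$. By (4), heights and lengths are the integrals of $\cot\psi$ and $1/\sin\psi$ against $d\tau$. The two estimates show that small masses contribute uniformly little to these integrals. The rest converges by Proposition 6. ∎

## 5 Controlling the curvature

Let $I$ be an interval of contour times and $\sigma$ an interval of heights. Consider the points of $X$ that lie on the ribs of $I$ and have height in $\sigma$. Write $\mathsf A(I,\sigma)$ for the rescaled area of this region. Its total curvature is
$$K(I,\sigma)=2a\cdot\#\{\text{cone points in the region}\}-\mathsf A(I,\sigma)/a.$$
We put $K(I)=K(I,\mathbb R)$. If $I$ is the contour of a subtree of mass $\psi$, then $K(I)=2\psi$ by (5).

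Let $\ell(I,h)$ be the rescaled length of the level set at height $h$ within the ribs of $I$. Then $\mathsf A(I,\sigma)=\int_\sigma\ell(I,h)\,dh$. Let $h^*$ be the largest height in $X^\circ$.

**Proposition 9.** *For all $M,\eta>0$ there is a $C$ such that the following holds for small $a$, with probability at least $1-\eta$. For all $I$ and all $\sigma\subset[h^*-M,h^*]$,*
$$|K(I)|\le C(|I|^{2/5}+a^{3/4}),\qquad|K(I,\sigma)|\le C(|\sigma|^{1/3}+a^{1/2}).\tag{9}$$

Since $A$ is tight, we may restrict to $\{A\le A_0\}$. On this event the laws for different $m$ have bounded densities with respect to each other. We therefore assume $m\ge9$ in this section.

### 5.1 An exponential supermartingale

We call a subtree *tame* if all its masses are less than $1$. By (4), heights in a tame subtree increase towards its root.

Run the Lévy process of Section 4.2, with its subtrees and without any constraint on the mass. In addition, kill it at the first jump that would put a non-tame subtree on the right.

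Let $(b_t)$ be any predictable real process. Give the path the value $b=b_t$ at time $t$, and hang the subtree of a jump at time $t$ from this value. This defines $K_t(\sigma)$, $\mathsf A_t(\sigma)$ and $\ell_t(h)$ for the right side of the path up to time $t$, including its subtrees.

**Lemma 10.** *Let $\sigma$ be bounded below and $|\theta|\le1/a$. Set to zero after killing, the processes*
$$\exp\big(\theta K_t(\sigma)+(1-8\theta^2)\mathsf A_t(\sigma)\big)\qquad\text{and}\qquad\exp\ell_t(h)$$
*are supermartingales.*

*Proof.* We work with the unscaled variable $b$. Both exponentials give a factor $e^{g(b)}$ to each leaf, and a factor $e^{-\bar f(b)\,dt}$ to each element of the contour.

- In the first case $g=2a\theta\mathbf 1_\sigma$, and $\bar f(b)=\int_0^\infty f(b-y)e^{-y}dy$ with $f=(\theta+8a\theta^2-a)\mathbf 1_\sigma$. Let $b_1$ be the lower end of $\sigma$.
- In the second case $g=f=0$, and $\bar f(b)=-\sqrt a\,e^{b_1-b}\mathbf 1_{b\ge b_1}$, where $b_1=h/\sqrt a$.

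In both cases $\bar f'=f-\bar f$ above $b_1$.

Let $Z(b,\psi)$ be the weight, with these factors, of tame trees whose root has value $b$ and mass $\psi$. We claim that

$$\int_0^1Z(b,\psi)\,d\psi\le\frac\lambda2+\bar f(b).\tag{10}$$

By monotone convergence we may bound the number of leaves, so that $Z$ is bounded. Removing the root edge and using (4) gives, in the sense of distributions on $0<\psi<1$,
$$\cot\psi\,\partial_bZ\le\partial_\psi Z-(\lambda+2\bar f)Z+Z*Z+xe^g\delta_a,\qquad Z(b,1)=0.$$

For $u=\pm2$ define
$$Z^{\cos}=\int Ze^{-u\psi}\cos\psi\,d\psi,\qquad Z^{\sin}=\int Ze^{-u\psi}\sin\psi\,d\psi,\qquad D=\frac{\lambda-u}2+\bar f-Z^{\cos}.$$
Integrate the inequality against $e^{-u\psi}\sin\psi$. The boundary terms vanish. By the addition formula for the sine, the convolution contributes at most $2Z^{\cos}Z^{\sin}$. We obtain, for $b>b_1$,
$$D'\ge(2Z^{\sin}-1)D+\Big[f+\frac{\lambda-u}2-xe^{g-au}\sin a\Big].$$

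The bracket is nonnegative. Indeed $e^w\le1+w+2w^2$ for $|w|\le3$, and so
$$xe^{a(2\theta-u)}\sin a\le\frac1{2a}+\theta-\frac u2+8a\theta^2+8a.$$
This suffices on $\sigma$ because $m\ge9$. The case $\theta=0$ covers the points where $f=g=0$.

For $b\le b_1$ we have $Z\le W$. By Lemma 5, $D\ge-\kappa(u)/2-\sqrt a>0$ there. Gronwall's inequality now gives $D\ge0$ everywhere. Average over $u=\pm2$, and use that $\cosh(2\psi)\cos\psi\ge1$ on $[0,1]$. This proves (10).

Let $w$ be the total weight of tame trees. By (10), the exponential has relative drift $\int Z-w-\bar f\le\lambda/2-w$. The killing rate is $\lambda-\int W-w$, which is at least $\lambda/2-w$. ∎

Let $\mathcal L'$ be $\sqrt a\,\mathcal L$ restricted to leaf edges whose masses are below $\pi$ and whose right subtrees are tame. We measure heights from the start of the edge. The quantities $K(\sigma)$ and $\mathsf A(\sigma)$ refer to its right side.

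**Lemma 11.** *For every interval $\sigma$, all $v\ge a^2$, $y>0$ and $p\ge1$,*
$$\mathcal L'\big(|K(\sigma)|\ge y,\ \mathsf A(\sigma)\le v\big)\le C(1+v^{-1})e^{-y/(2\sqrt v)},\qquad\mathcal L'\big(\mathsf A(\sigma)^p\big)\le C_p|\sigma|^p.$$

*Proof.* Apply (8) to the process of Lemma 10. Its leaf measure is smaller than $\mathcal L$, so $\mathcal L'$ is at most a constant times the law of its post-infimum path.

Let $b_t$ be the integral of $\cot(\psi-\inf\psi)$ since the start of the current excursion above the infimum. Here the integrand is set to zero when its argument is at least $\pi$. This process is predictable, and it gives the correct heights on the last excursion.

By the maximal inequality and Lemma 10, the final values of $\ell_t(h)$ and $\mathsf A_t(\sigma)$ have uniform exponential tails. The second bound follows by integrating over $h\in\sigma$.

For the first bound, let $T_i$ be the first time at which $\mathsf A_t(\sigma)\ge iv$. The expected number of these times before killing is at most $1+C/v$. Consider the last $T_i$ strictly before the infimum. On the event in question, $K(\sigma)$ is the difference of two increments of $K_t(\sigma)$ that start at $T_i$, each over a stretch of area at most $2v$.

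Restart the supermartingale at $T_i$ with $\theta=\pm v^{-1/2}$. The conditional probability that one of these increments exceeds $y/2$ in absolute value is at most $2e^{16-y/(2\sqrt v)}$. Summing over $i$ gives the claim. Intervals $\sigma$ that are unbounded below follow by taking limits. ∎

### 5.2 Chaining

*Proof of Proposition 9.* For every $j\ge0$ with $2^{-j}\ge a^4$, choose an independent uniform point in each dyadic interval of length $2^{-j}$. A *link* of generation $j$ is an interval in $[0,A]$, of length at most $4\cdot2^{-j}$, that joins a point of generation $j$ to one of generation $j$ or $j+1$.

For $2^{-l}\ge a^2$, a *strip* of generation $l$ is a cell of the grid $U+2^{-l}\mathbb Z$ that meets $[h^*-M,h^*]$. Here $U$ is an independent uniform variable on $[0,1]$.

With high probability none of the chosen points has height above $h^*+1$. Indeed, none is then within contour time $a^5$ of the root, and near the root (4) applies. We call an interval *tame* if all subtrees whose contour it contains are tame.

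*Links and strips.* For a link of generation $j$ and a strip of generation $l$, put $\rho=\min(2^{-j},2^{-l})\vee a^2$. Call the pair *bad* if the link is tame and $|K|>2L\rho^{2/5}$ on it, where $L\ge4$ is large.

The two endpoints of a link span a $2$-skeleton, and the link consists of the inner sides of its two leaf edges. By the description of $\mathbf N_2$, the expected number of bad pairs of generations $(j,l)$ is at most
$$C\,4^j2^l\int_{-M-2}^\infty\mathcal L'\Big(|K((w,w+2^{-l}])|>L\rho^{2/5},\ \mathsf A(\mathbb R)\le4\cdot2^{-j}\Big)\,dw.$$

Apply Lemma 11 with $v=L\rho^{9/10}$. If $j\ge l$, the area in the strip is automatically at most $v$. Otherwise we use the moment bound to control the event that it exceeds $v$. In both cases the integrand is at most $C_p(\rho/L)^p$ for every $p$.

For $w>0$ the event forces the leaf edge to rise by $w$, so that $Y_\pi\ge w$. Lemma 8 and the Cauchy–Schwarz inequality therefore make the integral converge, with a bound of the same form. Since $4^j2^l\le C\rho^{-5}$, the expected total number of bad pairs is at most $C_M/L$.

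The same argument with $\sigma=\mathbb R$ gives $|K|\le2L(2^{-j}\vee a^2)^{2/5}$ on all tame links of generation $j$, outside an event of probability $C/L$. We now work on the event where these bounds and Lemma 7 hold.

*Tame intervals.* Consider the first and last point of each generation in an interval $I$ with $|I|\le1$. They express $I$ as a signed sum of links inside $I$, together with two end pieces. There are boundedly many links of each generation with $2^{-j}\le|I|$. Each end piece contains at most one leaf, so it contributes at most $3a$ to any $K$. Summing over generations proves the first bound in (9) for tame $I$.

Similarly, $\sigma$ is a union of at most two strips of each generation with $2^{-l}\le|\sigma|$, and two parts of finest strips. On a part of a finest strip, $|K|$ is bounded by its value on the whole strip plus twice the hyperbolic area of that strip. The formula for the area element bounds this area by $2a^{1/2}|I|$. Summing $\rho^{2/5}$ over $j$ and $l$ proves the second bound for tame $I$.

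*All intervals.* A non-tame subtree contains a vertex of mass at least $1$ whose two child subtrees are tame. One of them has mass at least $1/2$. By the first bound, its contour has length at least some $c>0$. So every interval shorter than $c$ is tame, and a general interval is a union of boundedly many of these. ∎

## 6 From the spine to the metric

All lengths and areas in this section are rescaled, and we identify the contour with $\mathbb R/\mathbb Z$.

Take any sequence $a\to0$. By Sections 4 and 5 and Skorokhod's theorem, we can pass to a subsequence $(X_i)$ and couple it so that almost surely:

- **(C1)** $A_i\to A>0$, and every $k$-skeleton converges with its masses, heights and lengths.
- **(C2)** The times $s_1,s_2,\dots$ converge to a dense sequence. The law $\Lambda_i$ of the coordinates $(s,h)$ of a uniform point of $X_i$ converges weakly to a measure $\Lambda$.
- **(C3)** For large $i$ the conclusions of Lemma 7 hold at both cusps. For each $M$, the bounds (9) hold with a constant independent of $i$.

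The limits in (C2) are functions of those in (C1). The limit of $s_j$ is the asymptotic fraction of samples that precede it, and $\Lambda$ is the limit of the empirical measures of the samples. Here we use that a uniform point lies $O(\sqrt a)$ below a uniform contour point.

Hence the joint law of these limits does not depend on the subsequence. Any two such subsequences can be coupled to have the same limits, and then merged into one. To prove Theorem 1, it therefore suffices to show that a sequence satisfying (C1)–(C3) converges almost surely. From now on constants may depend on the sequence, and $o(1)$ refers to $i\to\infty$.

### 6.1 Level sets

Fix a large $k$, and call the $k$-skeleton simply the skeleton. Each subtree hanging from it has contour length at most $\varepsilon$, where $\varepsilon\to0$ as $k\to\infty$. By (9) these subtrees have masses $O(\varepsilon^{2/5})$, so their heights increase towards the skeleton.

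For a contour time $s$, go up its rib to the spine, and continue along the spine to the first point $p(s)$ of the skeleton. Let $\beta(s)$ be the height of $p(s)$. We parametrize this curve by height as $\Gamma_s(h)$, for $h\le\beta(s)$. Its speed is at most $2$.

For the few $s$ beyond $o$ we put $p(s)=o$. The curve $\Gamma_s$ then ends within $o(1)$ of $o$.

If $h<\min_I\beta$, then $s\mapsto\Gamma_s(h)$ traces monotonically a level arc of length $\ell(I,h)$ as $s$ runs through $I$.

**Lemma 12.** *Suppose that the hanging subtrees that meet $I$ have contour length at most $\varepsilon$, and fix $\xi\in(0,1]$. For large $i$ and almost every $h\le\min_I\beta$ in a bounded range,*
$$|\partial_h\ell(I,h)|\le C\big(\varepsilon^{1/5}+\xi^{1/3}+|I|/\xi^2\big).\tag{11}$$
*If also $h+\xi\le\min_I\beta$, then*
$$|\partial_h\ell(I,h)|\le C\big(\varepsilon^{1/5}+\xi^{1/3}+\ell(I,h)/\xi\big).\tag{12}$$

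*Proof.* Differentiating the formula for the area element and using (4) gives

$$\partial_h\ell(I,h)=\frac{\ell(I,h)}{\sqrt a}-\sum|\tan\psi|,\tag{13}$$

where the sum runs over the times in $I$ at which the contour crosses height $h$.

The part of $I$ below height $h$ consists of the contours $I_j$ of complete subtrees, with masses $\psi_j$, and of at most two partial contours. The part above $h$ contributes $-\ell/\sqrt a$ to $K(I,(-\infty,h])$. Each complete subtree contributes $2\psi_j$ and crosses twice. The partial ones contribute $O(\varepsilon^{2/5})$ by (9). Thus
$$\partial_h\ell(I,h)=-K(I,(-\infty,h])+O\Big(\varepsilon^{2/5}+\sum_j\psi_j^3\Big).$$

By (9) again, $\sum\psi_j^3\le C\sum|I_j|^{6/5}+Cna^{9/4}\le C\varepsilon^{1/5}$. The second bound in (9) now shows that $\partial_h\ell$ varies by at most $C(\varepsilon^{1/5}+\xi^{1/3})$ over a range of heights of size $\xi$.

On $[h-\xi,h]$ the function $\ell$ is nonnegative and has integral at most $C|I|$, which gives (11). Its nonnegativity at $h-\xi$ and $h+\xi$ gives (12). ∎

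In particular $\ell(I,\cdot)$ is uniformly Lipschitz below $\min_I\beta$. Since its integral is at most $C|I|$, we also have $\ell(I,h)\le C|I|^{1/2}$ there.

### 6.2 Near the skeleton

We identify the skeleta of the $X_i$ by parametrizing each edge proportionally to $\tau$. Then $p_i$ is a monotone map from $\mathbb R/\mathbb Z$ to the contour of the skeleton. By (C1) and (C2), it converges to a monotone map $p$ at the continuity points of $p$.

Call a point $y$ inside an edge *good* if the limiting mass is continuous at $y$ and differs from $\pi/2$, and $p$ is not constant on an interval mapped to $y$. Almost every point is good with respect to arc length.

**Lemma 13.** *Let $y$ be good and $\delta>0$.*

1. *There is an arc $J$ around $y$ with the following property for large $i$. Every sub-arc of $J$ has length at most $1+\delta$ times the distance in $X_i$ between its endpoints.*
2. *Let $J'$ be a sufficiently short arc around $y$. For either side of $J'$, consider the points $\Gamma_s(h)$ with $p(s)$ on that side and $h$ in the range of heights of $J'$. Their area is bounded below uniformly in large $i$.*

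*Proof.* Let $\chi=\min(\psi(y),\pi-\psi(y))\in(0,\pi/2)$, and take $\delta'$ small compared with $\delta$, $\chi$ and $\pi/2-\chi$. Choose $J'$ so short that $|\psi-\psi(y)|\le\delta'$ on $J'$ for large $i$. Also require that the contour intervals $I^\pm$ of its two sides have length at most $\varepsilon'$. For small $\varepsilon'$, the bound (11) with $\xi=\varepsilon'^{1/3}$ is then at most $\delta'$ on all subintervals of $I^\pm$.

The height is monotone on $J'$, with range $(h_1,h_2)$. Let $\Omega$ be the set of points $\Gamma_s(h)$ with $s\in I^+\cup I^-$ and $h_1<h<h_2$. For a point of $\Omega$, let $f$ be the length of the level arc that joins it to $J'$. This function is continuous and vanishes on $J'$.

Its derivative along level sets is $1$ in absolute value. By (13) and (11), its derivative along ribs is $-\tan\chi+O(\delta')$, the main term coming from the crossing of $J'$. Hence
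$$F=\frac h{\cos\chi}+f\sin\chi$$
has a gradient of norm $1+O(\delta')$. Along $J'$ it changes at rate $1+O(\delta')$.

The boundary of $\Omega$ lies in the level $h_1$ and in the two curves $\Gamma_s$ that descend from the top of $J'$. On these curves $f\ge\frac12(h_2-h)\tan\chi$. Integrating over $h$ proves the second claim.

The same inequality shows that $\Omega$ contains a ball around $y$ whose radius does not depend on $i$. If $J$ is short enough, geodesics between its points stay in this ball. Comparing their length with the change of $F$ proves the first claim. ∎

The lemma has three consequences.

First, every arc of the skeleton carries a positive amount of contour time on both sides. So $p$ is continuous, and $p_i\to p$ and $\beta_i\to\beta$ uniformly.

Second, for each $\xi>0$ the functions $\ell_i(I,h)$ converge uniformly on bounded parts of $\{h\le\min_I\beta-\xi\}$. Indeed, they are equicontinuous by Lemma 12. Their limit is determined by $\int\ell_i(I,h)g(h)\,dh=A_i\int\mathbf 1_I(s)g(h)\,d\Lambda_i$.

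Third, we can control the origin. Apply the second claim near $o$. For every $r>0$, the area within distance $r$ of the boundary of $X^\circ$ at the tip is bounded below along every coupled subsequence. Its reciprocal is therefore tight. By the symmetry between the cusps, the same holds for the area of $\{h_0\le h\le h_0+r\}$.

Let $h_*=\min\beta$ be the lowest height on the $k$-skeleton. It follows that $\mathbb P(h_*>h_0+2r)\to0$ as $k\to\infty$, uniformly in small $a$. In particular $h_0$ is tight, and we may add the following to the coupling:

- **(C4)** The heights $h_0$ converge, and the limit of $h_*-h_0$ tends to zero as $k\to\infty$.

One range of heights now serves for all $k$, so the constants in Lemma 12 do not depend on $k$. The diameter of $X_i^\circ$ is bounded, since every point can descend to the short horocycle at height $h_0$.

### 6.3 Away from the skeleton

Put $\delta=\varepsilon^{1/5}$. Note that $\beta$ is constant along each curve $\Gamma_s$, so it is well defined as a function on the surface.

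**Lemma 14.** *Fix $r>0$. Let $\gamma$ be a path of bounded length in $X_i$ from $\Gamma^i_s(h)$ to $\Gamma^i_{s'}(h')$, along which $h_*\le h\le\beta-r$. Then, uniformly as $i,j\to\infty$,*
$$d_j\big(\Gamma^j_s(h),\Gamma^j_{s'}(h')\big)\le(1+C\delta)\,\mathrm{length}(\gamma)+o(1).$$

*Proof.* Choose $\xi\le r/4$ with $\xi^{1/3}\le\delta$, and put $\rho=\delta\xi$. By cutting $\gamma$ into boundedly many pieces, we may assume that its length is at most $\rho$.

The map $(s,h)\mapsto\Gamma_s(h)$ is continuous and has connected fibers. So the contour times of the points of $\gamma$ form a connected set $I$. On $I$ we have $\beta>h_*$, so $I$ is a proper interval. Also $\min_I\beta$ exceeds every height on $\gamma$ by at least $2\xi$.

Let $f$ be the signed length of the level arc from $\Gamma_s$ to a point. In the coordinates $(f,h)$ the metric is

$$dh^2+(df-u\,dh)^2,\tag{14}$$

where $u$ is the derivative of $f$ along the ribs. By (12), $|u|\le C\delta$ as long as $|f|\le4\rho$. So $|f|\le2\rho$ all along $\gamma$, and
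$$e_i:=\sqrt{\ell_i([s,s'],h')^2+(h-h')^2}\le(1+C\delta)\,\mathrm{length}(\gamma).$$

By Section 6.2 we have $e_j=e_i+o(1)$, and (12) applies to the same region in $X_j$. There we take the path whose point at time $\vartheta\in[0,1]$ has height $h+\vartheta(h'-h)$ and lies a fraction $\vartheta$ of the way from $\Gamma_s$ to $\Gamma_{s'}$. By (14) its length is at most $(1+C\delta)e_j$. ∎

### 6.4 The scaling limit

*Proof of Theorem 1.* Let $Q$ be the product of $\mathbb R/\mathbb Z$ with a compact interval containing all heights of the $X_i^\circ$. Map $Q$ to $X_i$ by $(s,h)\mapsto\Gamma^i_s(h)$, after truncating $h$ to $[h_0,\beta_i(s)]$. The image is within $o(1)$ of $X_i^\circ$. Let $D_i$ be the resulting pseudometric on $Q$.

The $D_i$ are equicontinuous. To join two nearby points of $Q$, descend to a height below $\min_I\beta$, where $I$ is the short interval between them. Then cross along a level arc of length at most $C|I|^{1/2}$, and ascend.

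So $D_i$ converges uniformly along subsequences. By (C2), along such a subsequence $X_i^\circ$ converges in the Gromov–Hausdorff–Prokhorov sense to the quotient of $Q$ by the limit $D$, with the measure $A\Lambda$.

We claim that any two subsequential limits satisfy

$$D'\le(1+C\delta)D+2(h_*-h_0).\tag{15}$$

Fix $\eta>0$. By Lemma 13, we can choose finitely many disjoint arcs of the skeleton that have the first property of that lemma and cover all of it except length $\eta$. These arcs and the closures of the remaining components form a finite family of *pieces*.

For $r>0$, associate with each piece $\mathsf P$ the closed *zone*
$$\{\Gamma_s(h):\ p(s)\in\mathsf P,\ h\ge\beta(s)-r\}.$$
We add the cusp beyond $o$ to the zone of the piece containing $o$. We take $\{h\le h_*\}$ as one further zone. Let $N$ be the number of zones, which does not depend on $r$.

Let $\gamma$ be a geodesic in $X_i$ between the images of two points of $Q$. Mark its first entrance into a zone and its last exit from that zone, and repeat with the rest of $\gamma$. This splits $\gamma$ into at most $N$ *visits* and at most $N+1$ paths outside the zones. Lemma 14 transfers the latter paths to $X_j$.

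For a visit, consider the points of $X_j$ with the same coordinates as its entrance and exit. There are three cases.

- For the zone of a chosen arc, both points are within $2r+o(1)$ of the arc, in $X_i$ as well as in $X_j$. Travel along the arc in $X_j$. By Lemma 13 and the convergence of arc lengths, this costs at most $1+\delta$ times the length of the visit, plus $Cr+o(1)$.
- For another piece, travel along the piece. This costs at most its length plus $4r+o(1)$.
- For the zone $\{h\le h_*\}$, descend to height $h_0$ and ascend again. This costs at most $2(h_*-h_0)+o(1)$.

Altogether,
$$D_j\le(1+C\delta)D_i+2(h_*-h_0)+\eta+CNr+o(1).$$
Letting first $r$ and then $\eta$ tend to zero proves (15).

The diameters are bounded and both limits carry the measure $A\Lambda$. By (15), any two subsequential limits of $X_i^\circ$ are thus at Gromov–Hausdorff–Prokhorov distance at most $C(\delta+h_*-h_0)$. These limit spaces do not depend on $k$, while the bound tends to zero as $k\to\infty$ by (C4). So they coincide, and $X_i^\circ$ converges. ∎

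*Proof of Theorem 2.* Fix a large $k$. A further sample is joined to the skeleton by a path of positive duration and small mass, so it lies strictly below the skeleton. Hence $\Lambda$-almost every $(s,h)$ satisfies $h<\beta(s)$.

On the set $\{h<\beta(s)\}$, the measure $A\Lambda$ equals $\ell(ds,h)\,dh$, and $\ell$ is continuous. So for almost every point we have $h>h_0$, and $\ell(\cdot,h)$ gives positive mass to every interval immediately to the left or right of $s$.

At such a point, the coordinates $(f,h)$ of Lemma 14 map a neighborhood in $X_i$ onto a Euclidean square whose size does not depend on $i$. By (14), they preserve area and distort lengths by a factor at most $1+C\delta$. On a smaller concentric disk they distort distances by at most the same factor. These charts pass to the limit. Since $\delta\to0$ as $k\to\infty$, this proves the second statement, and it shows that the dimension is at least $2$.

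For the upper bound, the image of the skeleton in $\mathbf X$ has finite length. The rest of $\mathbf X$ is covered by the images of countably many rectangles $I\times\sigma$ with $\max\sigma<\min_I\beta$. By (11) and (14), each of these is a Lipschitz image of a planar set. ∎

## 7 Outlook

Our theorem concerns a random number of cone points. We expect the same convergence for a fixed number $n$ with $a^2n$ tending to a positive constant. This would need a local limit theorem for $n$, together with a version of Proposition 9 under that conditioning.

Several properties of $\mathbf X$ remain to be proved. We expect it to be homeomorphic to the sphere, and to converge after rescaling to the Brownian sphere when its area is large. The identification with $R^2$ gravity is so far only heuristic. Proposition 9 bounds the curvature from above in nearly the way that white noise would. The unbounded variation of the mass in Proposition 6 shows that its fluctuations survive in the limit. Can one show that they are Gaussian, and construct $\mathbf X$ directly in conformal coordinates?

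Finally, the two cusps served as the origin and the root of the spine. A tree bijection for surfaces with only cone points, as asked for in [22], could remove them. The limit should then be a random surface without marked points, which becomes a round sphere when its area is small.
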